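\documentclass[a4paper,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\Ib}{I_\bullet}
\newcommand{\Iw}{I_\circ}
\newcommand{\wb}{w_\bullet}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\supp}{\operatorname{supp}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\large\bf CLASSIFICATION OF QUANTUM\\ SPHERICAL VARIETIES}
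\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
For a connected reductive group $G$ and $q$ not a root of unity we classify the $U_q(\g)$-invariant algebras without zero divisors in which every simple module occurs at most once. Each of them lies in a unique maximal one with the same weight lattice. The maximal ones correspond to explicit data, consisting of a quantum torus and at most two scalars for each simple root, and the normal ones are cut out of them by valuations. As a consequence, an irreducible symmetric space has exactly one quantization, up to a finite cocycle twist, unless it is hermitian. In the hermitian case the quantizations form a projective line.
\end{abstract}

\section{Introduction}
Fix a connected complex reductive group $G$, write $\g$ for its Lie algebra, and fix $q\in\C^\times$ which is not a root of unity. An irreducible affine $G$-variety $M$ is spherical if no simple module occurs twice in $\C[M]$. Symmetric spaces, closures of orbits of highest weight vectors, and $G$ itself under $G\times G$ are examples.

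By a \emph{quantum spherical variety} we mean a unital algebra $A$ with a $U_q(\g)$-invariant multiplication such that
$$A=\bigoplus_{\la\in\Gamma}V_\la$$
is a sum of pairwise non-isomorphic simple finite dimensional modules, and a product of two highest weight vectors is never zero. The last condition holds if $A$ has no zero divisors, and turns out to be equivalent to this. The set $\Gamma$ is the \emph{weight monoid} of $A$. We call $A$ \emph{normal} if $\Gamma$ is finitely generated and saturated in $\Z\Gamma$.

Donin \cite{D1,D2} posed two problems for a homogeneous space: to construct a quantization of its function algebra invariant under the quantum group, and to include it in a family with a second parameter. For spherical varieties we consider the following stronger forms. The first problem is to find all quantum spherical varieties. The second is to determine, for a given $M$, how many parameters its quantizations have.

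Many examples are known. Highest weight orbits are quantized in \cite{DGM}. Symmetric spaces are quantized in \cite{DS,No,Le}, with a second parameter in the hermitian case. Further examples come from generalized Satake diagrams \cite{RV} and from conjugacy classes \cite{Mu}. Classification results are more limited. Podle\'s \cite{Po} found all quantum $2$-spheres. Letzter \cite{Le} characterized her quantum symmetric pairs among coideal subalgebras with a prescribed classical limit. Formal quantizations of symmetric spaces are classified in \cite{DNTY}, and Hoshino \cite{Ho} treats semisimple orbits in type $A$ for numerical $q$. The classical spherical varieties are classified by the work of Luna, Losev, Bravi, Pezzini and others \cite{Lu,Lo,BP}. To our knowledge there has been no quantum counterpart of that classification.

Here we give one, for every $G$. We assume no classical limit, no $*$-structure and no embedding in a quantum group. Theorem \ref{main} attaches to each quantum spherical variety a \emph{spherical datum} and shows that the datum and the weight monoid determine the algebra. It also constructs the maximal algebra for every datum. Theorem \ref{sub} selects the normal algebras inside the maximal ones. Theorem \ref{sym} solves the second problem for all irreducible symmetric spaces.

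The answer is more rigid than the classical one. Every spherical root is either a simple root or has the form $\al_i+\wb\al_j$, where $\wb$ is the longest element of a parabolic subgroup of the Weyl group. Moreover, $i\mapsto j$ is a partial isometry of the Dynkin diagram, as in \cite{BD}.

We invert the highest weight vectors of $A$. This step is modelled on the local structure theorem of \cite{BLV}, and quantum versions of it appear in \cite{Jo,BS}. Viewing $A$ as a deformation of the Cartan product follows \cite{AB}. The main observation is that, because $q$ is not a root of unity, conjugation by the highest weight vectors splits this deformation on the localized algebra. Only the action of the generators $F_i$ remains deformed, and it can be computed.

\section{The big cell of a quantum spherical variety}
Let $X$ be the weight lattice of $G$, $X^+$ the set of dominant weights, $\al_i$ $(i\in I)$ the simple roots, and $Q_+=\sum\N\al_i$, where $0\in\N$. Put $a_{ij}=\langle\al_j,\al_i^\vee\rangle$, and let $d_i$ be positive integers with $d_ia_{ij}$ symmetric. We write $(\al_i,\mu)=(\mu,\al_i)=d_i\langle\mu,\al_i^\vee\rangle$, $q_i=q^{d_i}$ and $[2]_i=q_i+q_i^{-1}$. The form is positive definite on the root lattice.

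Modules over $U=U_q(\g)$ are graded by $X$. The element $K_\beta$ acts on weight $\mu$ by $q^{(\beta,\mu)}$, and $K_i=K_{\al_i}$. We use the conventions of \cite{Ja}, but rescale $F_i$ so that
\begin{equation}\label{EF}
[E_i,F_j]=\delta_{ij}(K_i-K_i^{-1}).
\end{equation}
A multiplication is invariant if it respects weights and
$$E_i(ww')=E_i(w)w'+K_i(w)E_i(w'),\qquad F_i(ww')=F_i(w)K_i^{-1}(w')+wF_i(w').$$
Call $D$ a \emph{$\beta$-derivation} if it lowers weights by $\beta$ and $D(ww')=D(w)K_\beta^{-1}(w')+wD(w')$. An element $y$ of weight $-\beta$ defines the $\beta$-derivation $\ad(y)w=wy-yK_\beta^{-1}(w)$, and
\begin{equation}\label{Ead}
[E_l,\ad(y)]\,w=K_l(w)E_l(y)-E_l(y)K_\beta^{-1}(w).
\end{equation}

We need two standard facts \cite[Chapters 4--6]{Ja}. First, for $i\ne j$ and $n=1-a_{ij}$ let
$$S_{ij}=\sum_{N=0}^n(-1)^N{n\brack N}_{q_i}F_i^{n-N}F_jF_i^N .$$
Without assuming the Serre relations, \eqref{EF} and the Leibniz rules imply that $S_{ij}$ is an $(n\al_i+\al_j)$-derivation commuting with all $E_l$. The Serre elements in the $E_i$ are twisted derivations too. Second, $V_\la=U^-/\sum_iU^-F_i^{\langle\la,\al_i^\vee\rangle+1}$.

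A \emph{quantum torus} on a sublattice $\Xi\subset X$ is a graded algebra $\T=\bigoplus_{\la\in\Xi}\T_\la$ in which each $\T_\la$ is spanned by an invertible element. We set $\T_\la=0$ for $\la\notin\Xi$. Throughout, $t$ denotes a nonzero element of $\T_\la$. For $t'\in\T_\mu$ we have $tt'=\sigma(\la,\mu)t't$, where $\sigma$ is a bicharacter with $\sigma(\la,\la)=1$. Put
$$\Ib=\{k\in I:(\Xi,\al_k)=0\},\qquad \Iw=I\setminus\Ib,\qquad I_*=\{i\in\Iw: a_{ik}=0\text{ for all }k\in\Ib\}.$$
The letter $k$ always denotes an element of $\Ib$. Let $U_\bullet$ be the subalgebra generated by the $E_k,F_k,K_k^{\pm1}$, and $\wb$ the longest element of its Weyl group. Note that $(\la,\wb\al_j)=(\la,\al_j)$ for $\la\in\Xi$.

Now let $A$ be a quantum spherical variety and $\Xi=\Z\Gamma$. Inverting the highest weight vectors in the algebra which they span gives a quantum torus $\T$ on $\Xi$. Let us invert them in $A$ as well. If $a$ is a highest weight vector of weight $\la$ and $x\in U^+_\beta$, then
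\begin{equation}\label{xa}
x(wa)=x(w)a,\qquad x(aw)=q^{(\la,\beta)}a\,x(w).
\end{equation}
Every nonzero weight vector $w$ is carried to a highest weight vector by some $x$, so $a$ is not a zero divisor.

For $w$ of weight $\mu$ let $\supp w=\{\beta\in Q_+:U^+_\beta w\neq0\}$, a finite set. If $\beta$ is maximal in it, then $U_\beta^+w$ is the highest weight line of weight $\mu+\beta$. By \eqref{xa}, the support of $aw-\sigma(\la,\mu+\beta)q^{(\la,\beta)}wa$ lies in $\supp w\setminus\{\beta\}$. Repeating this step we obtain $a^Nw\in Aa$ and $wa^N\in aA$ for large $N$. Hence the highest weight vectors form an Ore set. Denote the localization by $\B$ and call it the \emph{big cell} of $A$.

Twisted derivations extend uniquely to an Ore localization. The relations \eqref{EF} and the Serre relations assert the vanishing of certain twisted derivations, so they persist. Thus $U$ acts on $\B$ and the multiplication is invariant. Right multiplication by $a^{-1}$ commutes with $U^+$ and $U_\bullet$. Therefore $\B$ is locally finite under each of these algebras, and its subalgebra of $U^+$-invariants is $\T$.

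\begin{prop}\label{cell}
For $(\nu,\beta)\in\Xi\times Q_+$ let $\B_{\nu,\beta}$ consist of the elements $w$ of weight $\nu-\beta$ such that
\begin{equation}\label{comm}
tw=\sigma(\la,\nu)q^{(\la,\beta)}wt\qquad\text{for all }t\in\T_\la,\ \la\in\Xi .
\end{equation}
These spaces form a grading of the algebra $\B$, with $\B_{\nu,0}=\T_\nu$. The operators $E_i$ and $F_k$ have degrees $(0,-\al_i)$ and $(0,\al_k)$. Let $\pi:\B\to\T$ be the homomorphism killing the components with $\beta\ne0$, and put $\hat w(x)=\pi(xw)$ for $x\in U^+$. Then $w\mapsto\hat w$ is an isomorphism
\begin{equation}\label{dual}
\B_{\nu,\beta}\longrightarrow\Hom\Bigl(\bigl(U^+/\textstyle\sum_kE_kU^+\bigr)_\beta,\ \T_\nu\Bigr).
\end{equation}
\end{prop}

\begin{proof}
Let $Y\subset Q_+$ be a finite set closed under passing to smaller elements. Consider the space of elements of weight $\mu$ with support in $Y$. Removing maximal elements from $Y$ one at a time filters this space. The quotient belonging to $\beta$ embeds in $\Hom(U_\beta^+,\T_\nu)$, where $\nu=\mu+\beta$. By \eqref{xa}, conjugation by $t$ acts on this quotient by the scalar
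$$\chi_{\nu,\beta}(\la)=\sigma(\la,\nu)q^{(\la,\beta)}.$$

The weight $\nu-\beta$ and the character $\chi_{\nu,\beta}$ determine the pair $(\nu,\beta)$, even if $\beta$ ranges over the whole root lattice. Indeed, suppose two pairs give the same weight and character. Then $\eta=\nu-\nu'=\beta-\beta'$ belongs to $\Xi$. Evaluating at $\la=\eta$ gives $q^{(\eta,\eta)}=1$, so $\eta=0$.

Hence the filtration splits into eigenspaces, and $\B=\bigoplus\B_{\nu,\beta}$. Weights and characters are multiplicative, so this is an algebra grading. The degree of $E_i$ follows from \eqref{xa}, and it shows that $\B_{\nu,0}=\T_\nu$. The operator $F_k$ commutes with both multiplications by $\T$, which gives its degree.

Each $\T_\nu$ is a trivial $U_\bullet$-module and $\B$ is semisimple over $U_\bullet$, so $\pi E_k=0$. Thus \eqref{dual} is well defined. It is injective because every nonzero $w$ is carried by $U^+$ to a nonzero element of $\T$.

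Finally, take $\la\in\Gamma$ with $\langle\la,\al_i^\vee\rangle$ large for all $i\in\Iw$. The weight space $V_\la[\la-\beta]$ is isomorphic to $(U^-/\sum_kU^-F_k)_{-\beta}$, so it has the dimension of the right side of \eqref{dual}. Since $V_\la$ is simple, this space injects into the quotient belonging to $\beta$, which is isomorphic to $\B_{\la,\beta}$. So \eqref{dual} is onto for $\nu=\la$, and multiplication by $\T$ gives the general case.
\end{proof}

Under \eqref{dual} the operations of $\B$ take the form
$$\widehat{E_iw}(x)=\hat w(xE_i),\qquad \widehat{F_kw}(x)=\pi([x,F_k]w),\qquad \widehat{ww'}(x)=\sum\pi(x_{(1)}w)\,\pi(x_{(2)}w').$$
Here $[x,F_k]$, $x_{(1)}$ and $x_{(2)}$ involve only the $E_i$ and $K_i^{\pm1}$. Therefore \emph{the graded algebra $\B$, together with the operators $E_i$ and $F_k$, depends only on $\T$}. We denote it by $\B(\T)$. It is functorial for graded isomorphisms of $\T$. Note also that an operator $D$ commuting with $U^+$ is determined by $\pi D$, since $\widehat{Dw}(x)=\pi D(xw)$.

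Every quantum torus on a lattice $\Xi$ generated by dominant weights occurs in this way. Indeed, take
$$A_0=\bigoplus_{\la\in\Xi\cap X^+}V_\la\ot\T_\la,$$
with the Cartan product $V_\la\ot V_\mu\to V_{\la+\mu}$ in the first factor.

For $j\in\Iw$ let $x_j\in\B_{0,\al_j}$ be the element with $E_lx_j=\delta_{lj}$. Let $\mm_j$ be the sum of the $\B_{0,\beta}$ with $\beta\in\al_j+\sum_k\N\al_k$. By \eqref{dual}, $\B_{0,\beta}=0$ for nonzero $\beta\in\sum_k\N\al_k$. So a vector of $\mm_j$ killed by all $E_k$ is a multiple of $x_j$, and $\mm_j$ is a simple $U_\bullet$-module with highest weight $-\al_j$. Fix a monomial in the $F_k$ carrying $x_j$ to a lowest weight vector $z_j\in\B_{0,\wb\al_j}$. For $j\in I_*$ we take $z_j=x_j$.

\begin{lem}\label{gen}
The algebra $\B(\T)$ is generated by $\T$ and the spaces $\mm_j$.
\end{lem}

\begin{proof}
Realize $\B(\T)$ as the big cell of $A_0$. The grading of $A_0$ by $\la$ extends to $\B(\T)$ and is preserved by $U$. It agrees with the grading by $\nu$, as one sees by carrying a vector homogeneous for both gradings into $\T$. Hence $F_j$ has degree $(0,\al_j)$ and $\pi F_j=0$. By \eqref{Ead}, $F_j-\ad(x_j)$ commutes with $U^+$. Its composition with $\pi$ vanishes, so $F_j=\ad(x_j)$. The subalgebra in question is therefore stable under all $F_i$. It contains $\T$, hence $A_0$, hence everything.
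\end{proof}

\section{Actions of the quantum group on the big cell}
In this section $\T$ is a quantum torus on a lattice generated by dominant weights, and $\B=\B(\T)$. We find all ways to define the missing operators $F_i$, $i\in\Iw$.

\begin{lem}\label{der}
Let $\beta\in Q_+$ be nonzero. Every $\beta$-derivation of $\B$ commuting with $U^+$ can be written uniquely as $\ad(p)+\delta$, where $p\in\T_{-\beta}$ and $\delta$ is a $\beta$-derivation which commutes with $U^+$ and vanishes on $\T$. The map $\delta\mapsto(\pi\delta(z_j))_{j\in\Iw}$ is a bijection onto the set of families $c_j\in\T_{-\beta-\wb\al_j}$ such that
\begin{equation}\label{res}
tc_j=q^{(\la,\al_j-\beta)}c_jt\qquad\text{for all }t\in\T_\la,\ \la\in\Xi.
\end{equation}
If $c_j$ is the only nonzero member, then $\delta$ has degree $(-\beta-\wb\al_j,-\wb\al_j)$. If $c_j\ne0$, then $(\beta,\beta)=(\al_j,\al_j)$.
\end{lem}

\begin{proof}
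Such a derivation $D$ preserves $\T$, and kills it if $\beta\notin\Xi$. Otherwise choose $p_0\ne0$ in $\T_{-\beta}$ and write $D(t)=f(\la)p_0t$. Put $\phi=\sigma(\cdot,-\beta)$ and $\psi=q^{-(\beta,\cdot)}$. The Leibniz rule reads
$$f(\la+\mu)=f(\la)\psi(\mu)+\phi(\la)f(\mu).$$
By symmetry in $\la$ and $\mu$, we get $f(\la)(\phi-\psi)(\mu)=f(\mu)(\phi-\psi)(\la)$. Since $\phi(\beta)\ne\psi(\beta)$, the function $f$ is a multiple of $\phi-\psi\ne0$. But $\ad(p_0)t=(\phi-\psi)(\la)p_0t$, and $\ad(p_0)$ commutes with $U^+$ by \eqref{Ead}. This gives the decomposition.

The map $\xi=\pi\delta$ satisfies
\begin{equation}\label{pt}
\xi(ww')=\xi(w)K_\beta^{-1}\pi(w')+\pi(w)\xi(w'),\qquad \xi(\T)=0,\qquad \xi E_k=0.
\end{equation}
We have $\mm_j=\C z_j+\sum_kE_k\mm_j$. By Lemma \ref{gen}, the elements $c_j=\xi(z_j)$ determine $\xi$, and hence $\delta$. Applying $\xi$ to the relation $tz_j=q^{(\la,\al_j)}z_jt$ gives \eqref{res}. If $c_j\ne0$, take $t=c_j$ in \eqref{res}. This gives $(\beta+\wb\al_j,\wb\al_j-\beta)=0$, which is the last assertion.

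Conversely, let the $c_j$ satisfy \eqref{res}. Put $\xi(z_jt)=c_jK_\beta^{-1}(t)$, and let $\xi$ vanish on all other graded components. Then \eqref{pt} holds. For $w'\in\T$ this is the definition, and for $w\in\T$ it is \eqref{res}. If both factors have nonzero second degree, then the second degree of $ww'$ contains at least two roots $\al_i$ with $i\in\Iw$, and both sides vanish. Also $\xi E_k=0$, because $z_j$ is a lowest weight vector.

By \eqref{dual} there is an operator $\delta$ with $\widehat{\delta w}(x)=\xi(xw)$. It commutes with $U^+$, kills $\T$, and has the stated degree. The expression $L(w,w')=\delta(ww')-\delta(w)K_\beta^{-1}(w')-w\delta(w')$ satisfies
$$\pi L=0,\qquad E_lL(w,w')=L(E_lw,w')+L(K_lw,E_lw').$$
Hence $\pi(xL(w,w'))=0$ for all $x\in U^+$, and $L=0$.
\end{proof}

By \eqref{Ead}, an $\al_i$-derivation $F_i$ satisfies \eqref{EF} exactly when $F_i-\ad(x_i)$ commutes with $U^+$. So the possible operators are
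\begin{equation}\label{Fi}
F_i=\ad(y_i)+\delta_i,\qquad y_i=x_i+b_i\qquad(i\in\Iw).
\end{equation}
Here $b_i\in\T_{-\al_i}$ is arbitrary, and $\delta_i$ corresponds to elements $c_{ij}\in\T_{-\al_i-\wb\al_j}$, $j\in\Iw$, subject to the following condition.

\medskip\noindent
{\bf(D1)} \ $tc_{ij}=q^{(\la,\al_j-\al_i)}c_{ij}t$ for all $t\in\T_\la$, $\la\in\Xi$.
\medskip

Suppose $c_{ij}$ and $c_{i'j'}$ are nonzero. Applying (D1) to each of them, with the other in the role of $t$, we get
$$0=(\al_{i'}+\wb\al_{j'},\wb\al_j-\al_i)+(\al_i+\wb\al_j,\wb\al_{j'}-\al_{i'})=2(\al_j,\al_{j'})-2(\al_i,\al_{i'}).$$
So the nonzero $c_{ij}$ define a partial isometry $i\mapsto j$ of the Dynkin diagram. In particular $d_i=d_j$, and each row and each column of $(c_{ij})$ has at most one nonzero entry. It follows that $\delta_i$ is homogeneous and $\delta_i(z_j)=c_{ij}$.

Since $\Xi$ is orthogonal to the $\al_k$, the element $b_i$ vanishes unless $i\in I_*$. For the same reason, $c_{ij}\ne0$ and $i\in I_*$ imply $j\in I_*$. For $i\in I_*$ we therefore have
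\begin{equation}\label{piF}
\pi(F_iw)=\pi(w)b_i-b_iK_i^{-1}\pi(w)+\sum_lc_{il}K_i^{-1}\pi(E_lw).
\end{equation}

Let $\la\in\Xi$, $i\in I$ and $m=\langle\la,\al_i^\vee\rangle$. Call $\la$ \emph{$i$-admissible} if $m\ge0$ and, in case $i\in I_*$, the following conditions hold.
\begin{itemize}
\item If $b_i=0$ and $c_{ii}\ne0$, then $m$ is even.
\item If $b_i\ne0$, write $c_{ii}=(q_i^2-1)s(1-s)b_i^2$ with $s\in\C$. Then
$$\sigma(\al_i,\la)=sq_i^r+(1-s)q_i^{-r}\quad\text{for some }r\in\{-m,-m+2,\dots,m\}.$$
\end{itemize}
The second condition does not change when $s$ is replaced by $1-s$.

\begin{lem}\label{one}
Let $i\in I_*$, and let $w\in\B$ have weight $\la$ with $m=\langle\la,\al_i^\vee\rangle\ge0$. Suppose that $E_lw=0$ for $l=i$ and for all $l$ with $c_{il}\ne0$. Then $\pi(F_i^{m+1}w)=0$ if and only if $\pi(w)=0$ or $\la$ is $i$-admissible.
\end{lem}

\begin{proof}
If $\la\notin\Xi$ and $\pi(w)=0$, the recursion below gives zero at once, so assume $\la\in\Xi$. Write $b=b_i$ and $c=c_{ii}$. These elements lie in the commutative domain $\bigoplus_n\T_{n\al_i}$. Put $\zeta=\sigma(\al_i,\la)$ if $b\ne0$, and $\zeta=1$ otherwise. Let $w_N=\pi(F_i^Nw)$. By \eqref{EF} we have $K_i^{-1}E_iF_i^Nw=\kappa_NF_i^{N-1}w$, where the scalar $\kappa_N$ depends only on $m$ and $N$. Then \eqref{piF} gives
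$$w_{N+1}=(\zeta-q_i^{2N-m})\,b\,w_N+\kappa_N\,c\,w_{N-1}.$$
This is the recursion for a tridiagonal determinant. Namely, $w_{m+1}=\det(\zeta b-B_m(b))\,w_0$, where $B_m(b)$ is the operator $bK_i^{-1}+F_i-cK_i^{-1}E_i$ on the simple $(m+1)$-dimensional module $W_m$ of the $i$-th copy of $U_{q_i}(sl_2)$.

In an extension field choose $u,u'$ with $u+u'=b$ and $uu'=c/(q_i^2-1)$. The eigenvalues of $B_m(b)$ are
$$q_i^ru+q_i^{-r}u',\qquad r=-m,-m+2,\dots,m.$$
This is due to Koornwinder \cite{Ko}, and we recall a proof. It is clear for $m=0$. For $m=1$ the characteristic polynomial is $(z-q_ib)(z-q_i^{-1}b)+(1-q_i^{-2})c$, which has the stated roots. On $W_m\ot W_1=W_{m+1}\oplus W_{m-1}$ the operator acts as $B_m(b)\ot K_i^{-1}+1\ot B_1(0)$. This is block triangular with diagonal blocks $B_1(e)$, where $e$ runs over the eigenvalues of $B_m(b)$. The claim follows by induction.

If $b\ne0$, take $u=sb$ and $u'=(1-s)b$. If $b=0$, then $u'=-u$. In both cases the determinant vanishes exactly when $\la$ is $i$-admissible.
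\end{proof}

It remains to impose the Serre relations. They lead to two more conditions.

\medskip\noindent
{\bf(D2)} \ For all distinct $i,j\in I_*$:
\begin{itemize}
\item[(a)] if $c_{ij}\ne0$ and $(b_i,b_j)\ne(0,0)$, then $c_{ij}=(q_i^2-1)b_jb_i$;
\item[(b)] if $a_{ij}=0$ and $b_i=b_j=0$, then $c_{ij}=c_{ji}$;
\item[(c)] if $c_{ij}=c_{ji}=0$ and $b_j\neq0$, then $-\al_j$ is $i$-admissible.
\end{itemize}
{\bf(D3)} \ $c_{ii}=0$ whenever $\wb\al_i=\al_i+\al_k$ for some $k\in\Ib$ with $a_{ik}=-1$.
\medskip

The diagram excluded by (D3) is the one excluded in the definition of generalized Satake diagrams in \cite{RV}.

\begin{prop}\label{serre}
Assume {\rm(D1)}. The operators \eqref{Fi}, together with the $E_i$ and $F_k$, define an action of $U$ on $\B$ if and only if {\rm(D2)} and {\rm(D3)} hold.
\end{prop}

\begin{proof}
Let $i\ne j$ be in $I$, $n=1-a_{ij}$ and $\beta=n\al_i+\al_j$. By Lemma \ref{der} we can write $S_{ij}=\ad(p_{ij})+\delta$ with $p_{ij}\in\T_{-\beta}$.

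\emph{The part $\delta$ always vanishes.} Otherwise $\pi S_{ij}(z_l)\ne0$ for some $l$, and $(\beta,\beta)=2d_l$. Then $F_i$ or $F_j$ has a component lowering the coefficient of $\al_l$ in the second degree. This means that $c_{il}\ne0$ or $c_{jl}\ne0$, so $d_l$ equals $d_i$ or $d_j$. But $(\beta,\beta)=2nd_i+2d_j$, a contradiction.

So $S_{ij}=0$ if and only if $p_{ij}=0$, that is, if and only if $\pi S_{ij}$ kills $\T$. This is automatic unless $\beta\in\Xi$. Since $\langle\beta,\al_i^\vee\rangle>0$, the condition $\beta\in\Xi$ forces $i\in\Iw$. It also forces $i$ and $j$ to have no neighbours in $\Ib\setminus\{j\}$.

\emph{Suppose $j\in\Ib$ and $\beta\in\Xi$.} From $\langle\beta,\al_j^\vee\rangle=na_{ji}+2=0$ we get $a_{ij}=a_{ji}=-1$ and $\wb\al_i=\al_i+\al_j$. Here $b_i=0$, and we may take $z_i=F_jx_i$. Let $m=\langle\la,\al_i^\vee\rangle$. Then $F_jt=0$, $\pi F_j=0$ and $F_it=(q_i^m-q_i^{-m})x_it$. Hence
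$$\pi S_{ij}(t)=-[2]_i\,\pi(F_iF_jF_it)=-[2]_i(q_i^m-q_i^{-m})q_i^{-m}c_{ii}t .$$
This vanishes for all $t$ exactly when $c_{ii}=0$. Conversely, in the situation of (D3), $c_{ii}\neq0$ implies $2\al_i+\al_k\in\Xi$. So these relations are equivalent to (D3).

\emph{Suppose $i,j\in I_*$.} For an operator $Z$ put $C_r(Z)=F_iZ-q_i^rZF_i$. Let $C$ be the product of the commuting maps $C_r$ for $r=1-n,3-n,\dots,n-1$. By the $q$-binomial theorem, $S_{ij}=C(F_j)$. Let $y$ have weight $-\eta$, and let $R_y$ and $L_y$ denote right and left multiplication by $y$. For $r=\langle\eta,\al_i^\vee\rangle$ the Leibniz rule gives
$$C_r(R_y)=R_{F_iy},\qquad C_{-r}(L_yK_\eta^{-1})=L_{F_iy}K_{\eta+\al_i}^{-1}.$$
Consequently
\begin{equation}\label{Sij}
S_{ij}=\ad(F_i^ny_j)+C(\delta_j).
\end{equation}

First let $c_{ij}=c_{ji}=0$. The subalgebra generated by $\T$ and $x_i$ is stable under $F_i$ and is killed by $\delta_j$. So $C(\delta_j)$ kills $\T$, and $p_{ij}=\pi(F_i^ny_j)$. By Lemma \ref{one} with $w=y_j$, the equation $p_{ij}=0$ is (D2c).

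Now let $c_{ij}$ or $c_{ji}$ be nonzero. Then $q_i=q_j$, $c_{ii}=c_{jj}=0$, and $a_{ij}=a_{ji}\in\{0,-1\}$. Thus $\delta_i(y_i)=\delta_j(y_j)=0$, $\delta_i(y_j)=c_{ij}$ and $\delta_j(y_i)=c_{ji}$. If $a_{ij}=0$, the Leibniz rule gives
$$F_iy_j=y_jy_i-y_iy_j+c_{ij},\qquad C(\delta_j)t=-\ad(c_{ji})t .$$
If $a_{ij}=-1$, it gives
\begin{gather*}
F_i^2y_j=y_jy_i^2-[2]_iy_iy_jy_i+y_i^2y_j+(1+q_i^2)c_{ij}y_i-[2]_iy_ic_{ij},\\
C(\delta_j)t=\ad(y_ic_{ji}-q_ic_{ji}y_i)\,t .
\end{gather*}
By (D1), in the second case $b_ic_{ij}=q_i^3c_{ij}b_i$ and $b_ic_{ji}=q_i^{-3}c_{ji}b_i$. Applying $\pi$ to \eqref{Sij} we obtain
\begin{align*}
p_{ij}&=b_jb_i-b_ib_j+c_{ij}-c_{ji}&&(a_{ij}=0),\\
p_{ij}&=b_jb_i^2-[2]_ib_ib_jb_i+b_i^2b_j+(1-q_i^4)(c_{ij}+q_i^{-3}c_{ji})b_i&&(a_{ij}=-1).
\end{align*}

If $b_i=b_j=0$, the equations $p_{ij}=p_{ji}=0$ amount to (D2b). Otherwise $\al_i,\al_j\in\Xi$, and by symmetry we may assume $c_{ij}\ne0$. Then (D1) gives $\sigma(\al_i,\al_j)=q_i^{2-a_{ij}}$. This forces $c_{ji}=0$, since otherwise $\sigma(\al_j,\al_i)$ would have the same value. Put $e=c_{ij}-(q_i^2-1)b_jb_i$. For $a_{ij}=0$ we find $p_{ij}=-p_{ji}=e$. For $a_{ij}=-1$ we find
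$$p_{ij}=(1-q_i^4)\,e\,b_i,\qquad p_{ji}=q_i^{-3}(1-q_i^4)\,e\,b_j .$$
In both cases the equations amount to $e=0$, which is (D2a).
\end{proof}

\section{Classification of quantum spherical varieties}
Call $\D=(\T,b_i,c_{ij})$ a \emph{spherical datum} if $\T$ is a quantum torus on a lattice $\Xi\subset X$, the elements $b_i\in\T_{-\al_i}$ and $c_{ij}\in\T_{-\al_i-\wb\al_j}$ $(i,j\in\Iw)$ satisfy (D1)--(D3), and the following condition holds.

\medskip\noindent
{\bf(D4)} \ The set $\Gamma(\D)$ of weights in $\Xi$ which are $i$-admissible for all $i\in I$ generates $\Xi$.
\medskip

An isomorphism of data is a graded isomorphism of quantum tori preserving the $b_i$ and $c_{ij}$. The set of \emph{spherical roots} of $\D$ is
$$\Sigma=\{\al_i:b_i\ne0\}\cup\{\al_i+\wb\al_j:c_{ij}\ne0\}.$$
By Proposition \ref{serre}, a datum defines an action of $U$ on $\B(\T)$. Let $A(\D)$ be the sum of all finite dimensional submodules.

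\begin{thm}\label{main}
\begin{enumerate}
\item[\rm(i)] $A(\D)$ is a quantum spherical variety with weight monoid $\Gamma(\D)$. In it, $V_\la V_\mu$ lies in the sum of the $V_\nu$ with $\nu\in\la+\mu-\N\Sigma$.
\item[\rm(ii)] Every quantum spherical variety is isomorphic to a subalgebra
$$A(\D,\Gamma)=\bigoplus_{\la\in\Gamma}V_\la\subset A(\D)$$
for some spherical datum $\D$ and some $\Gamma\subset\Gamma(\D)$ with $\Z\Gamma=\Xi$.
\item[\rm(iii)] Isomorphisms $A(\D,\Gamma)\to A(\D',\Gamma')$ exist only if $\Gamma=\Gamma'$, and in that case they correspond bijectively to isomorphisms $\D\to\D'$. In particular, the automorphism group of $A(\D,\Gamma)$ is $\Hom(\Xi/\Z\Sigma,\C^\times)$.
\end{enumerate}
\end{thm}

\begin{proof}
(i) The space $A(\D)$ is a subalgebra, and its highest weight vectors lie in $\T$. So it is a quantum spherical variety. It contains $t\in\T_\la$ exactly when $\la$ is dominant and $F_i^{m+1}t=0$ for all $i$, where $m=\langle\la,\al_i^\vee\rangle$.

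The vector $F_i^{m+1}t$ is killed by every $E_l$, so it lies in $\T_{\la-(m+1)\al_i}$. For $i\in\Ib$ it is zero. For $i\in\Iw\setminus I_*$ its weight is not in $\Xi$, so it is zero again. For $i\in I_*$ we apply Lemma \ref{one}. Hence the weight monoid is $\Gamma(\D)$.

By \eqref{Fi}, each homogeneous component of $F_i$ changes the first degree by $0$ or by an element of $-\Sigma$. So $V_\la=U^-\T_\la$ has first degrees in $\la-\N\Sigma$. This gives the assertion about products.

(ii) The big cell of $A$ is $\B(\T)$, and the operators $F_i$ on it have the form \eqref{Fi}. Proposition \ref{serre} gives (D2) and (D3). The algebra $A$ consists of locally finite vectors, so $\Gamma\subset\Gamma(\D)$ by the argument in (i). This gives (D4).

(iii) The big cell of $A(\D,\Gamma)$ is a subalgebra of $\B(\T)$. By \eqref{dual} it has the same graded dimension, so it equals $\B(\T)$. The elements $x_j$, $z_j$, $b_i$, $c_{ij}$ are defined in terms of the big cell and the action of $U$ on it. Hence an isomorphism of algebras induces an isomorphism of data, and it is determined by its restriction to highest weight vectors. Conversely, an isomorphism of data extends to the big cells and commutes with the operators \eqref{Fi}.
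\end{proof}

Now we determine which monoids $\Gamma$ give subalgebras. The answer is an analog of the description of affine embeddings in the theory of Luna and Vust \cite{LV}. Call a linear function $v:\Xi\to\Z$ a \emph{valuation} of $\D$ if $v(\gamma)\le0$ for all $\gamma\in\Sigma$.

\begin{thm}\label{sub}
Let $\Gamma$ be a finitely generated monoid with $\Z\Gamma=\Xi$ and $\Gamma=\Gamma(\D)\cap\Q_{\ge0}\Gamma$. Then $\bigoplus_{\la\in\Gamma}V_\la$ is a subalgebra of $A(\D)$ if and only if
$$\Gamma=\{\la\in\Gamma(\D):v_1(\la)\geq0,\dots,v_n(\la)\ge0\}$$
for some valuations $v_1,\dots,v_n$. In particular, every normal quantum spherical variety is obtained in this way.
\end{thm}

\begin{proof}
If $v$ is a valuation, the sum of the $\B_{\nu,\beta}$ with $v(\nu)\ge0$ is a $U$-stable subalgebra. This proves sufficiency.

Conversely, suppose $A=\bigoplus_{\la\in\Gamma}V_\la$ is a subalgebra. Let $v\ge0$ define a facet of the cone $\Q_{\geq0}\Gamma$, so that $\Gamma_v=\Gamma\cap\ker v$ spans $\ker v$ over $\Q$. If $v\geq0$ on $\Gamma(\D)$, this inequality is redundant. Assume that it is not. We show that $v$ is a valuation.

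Invert in $A$ only the highest weight vectors with weights in $\Gamma_v$. They form an Ore set by the argument of Section 2. The result is a $U$-stable subalgebra $\B^v\subset\B$, and $\T_\nu\subset\B^v$ implies $v(\nu)\ge0$.

Fix $i\in\Iw$ and put $m(\la)=\langle\la,\al_i^\vee\rangle$. If $b_i\ne0$, put $\zeta(\la)=\sigma(\al_i,\la)$. For $\la\in\Gamma_v$ the algebra $\B^v$ contains
\begin{equation}\label{log}
F_i(t)t^{-1}=(q_i^{m}-q_i^{-m})x_i+(\zeta-q_i^{-m})b_i ,
\end{equation}
where the last term is absent if $b_i=0$.

We claim that the characters $q_i^m$, $q_i^{-m}$, $\zeta$ of $\Gamma_v$ are distinct. If $m$ vanished on $\Gamma_v$, then $v$ would be a positive multiple of $m$, and so nonnegative on $\Gamma(\D)$. Suppose next that $\zeta=q_i^{\pm m}$ on $\Gamma_v$. Then $\zeta^2\ne1$, so $c_{ii}=0$ by (D1). Admissibility now gives $\zeta=q_i^r$ for a linear function $r$ on $\Xi$, with $|r|\le m$ on $\Gamma(\D)$. The function $m\mp r$ vanishes on $\Gamma_v$ and takes the value $2$ at $\al_i$. So $v$ is a positive multiple of it, and is again nonnegative on $\Gamma(\D)$. This proves the claim.

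By linear independence of characters, \eqref{log} shows that $x_i$ and $b_i$ belong to $\B^v$. Then so do $z_j$ and $c_{ij}=F_iz_j-\ad(y_i)z_j$. Hence $v(-\gamma)\geq0$ for all $\gamma\in\Sigma$.
\end{proof}

\begin{rem}
The algebra $A_0$ is a cocycle twist of a graded subalgebra of the quantized function algebra of $G$, which is a domain \cite[Chapter 9]{Jo}. So $\B(\T)$ is a domain, and every quantum spherical variety has no zero divisors.
\end{rem}

\begin{rem}
The proofs work over any algebraically closed field of characteristic zero, for example over the algebraic closure of $\C((h))$ with $q=e^h$. Given a flat $U_h(\g)$-invariant deformation of an affine spherical variety in the sense of \cite{D1}, take the sum of its isotypic components and extend scalars to this field. The result is a quantum spherical variety. So formal quantizations are covered as well, once $h$ is inverted. Roots of unity, and spaces with multiplicities such as the maximal orbits of \cite{D1} in rank greater than one, are not treated here.
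\end{rem}

\section{Quantization of symmetric spaces and other examples}
In this section $G$ is simple and simply connected, with fundamental weights $\omega_i$.

Let $\theta$ be an involution of $G$ and $K=G^\theta$. By a \emph{quantization} of $G/K$ we mean a quantum spherical variety which has the weight monoid $\Gamma$ of $G/K$ and a finite automorphism group. The last condition holds for $G/K$ itself. It excludes the degenerations of $G/K$, which carry an invariant $\Z$-grading.

We recall the classical facts that we need \cite{Ar,He}. For $\Xi=\Z\Gamma$, the set $\Ib$ consists of the black nodes of the Satake diagram. There is an involution $i\mapsto\bar i$ of $\Iw$ with $-\theta\al_i=\wb\al_{\bar i}$. The monoid $\Gamma$ is freely generated by the weights
$$\omega_i+\omega_{\bar i}\ \ (i\neq\bar i),\qquad 2\omega_i\ \ (i=\bar i\in I_*),\qquad\omega_i\ \ (i=\bar i\notin I_*).$$
The lattice $\Xi$ is fixed by $-\theta$ and contains $\gamma_i=\gamma_{\bar i}=\al_i+\wb\al_{\bar i}$. The $\gamma_i$, one for each orbit $\{i,\bar i\}$, form a basis of $\Xi\ot\Q$. No element $\al+\theta\al$, with $\al$ a root, is a root.

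Call an orbit $\{i,\bar i\}$ \emph{special} in either of two cases: $\al_i\in\Xi$, which implies $i=\bar i$; or $i\ne\bar i$ and these nodes are not orthogonal elements of $I_*$. Two further facts are read off from the list of Satake diagrams in \cite{Ar}. There is exactly one special orbit if $G/K$ is hermitian, and none otherwise. Two distinct fixed nodes of $\Iw$ with the same neighbours in $\Ib$ both lie in $I_*$.

\begin{thm}\label{sym}
Every quantization of $G/K$ is obtained from one with $\sigma=1$ by twisting with a $2$-cocycle of a finite grading group. If $G/K$ is not hermitian, there is exactly one quantization with $\sigma=1$, up to isomorphism. If $G/K$ is hermitian, these quantizations are parametrized by a projective line.
\end{thm}

\begin{proof}
Let $\D$ be the datum of a quantization, and suppose $c_{ij}\ne0$. Since $\al_i+\wb\al_j$ is fixed by $-\theta$, either $j=\bar i$, or $i$ and $j$ are distinct fixed nodes. We exclude the second case. In it $\al_i-\al_j\in\Xi$, so $i$ and $j$ have the same neighbours in $\Ib$ and lie in $I_*$. Then $\al_i+\al_j\in\Xi$, so $2+a_{ij}$ is even. Since $d_i=d_j$, this gives $a_{ij}=0$. If $b_i=b_j=0$, then (D2b) and (D1) give $(\Xi,\al_i-\al_j)=0$, which is absurd. Otherwise $\al_i,\al_j\in\Xi$ and there are two special orbits, which is impossible.

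So only the $c_{i\bar i}$ can be nonzero, together with $b_i$ for a special fixed node. By Theorem \ref{main}(iii), the automorphism group is finite exactly when every orbit carries a nonzero parameter.

We have $(\Xi,\al_i-\al_{\bar i})=0$, so (D1) says that $c_{i\bar i}$ is central in $\T$. If $b_i\ne0$, admissibility with $m=0$ gives $\sigma(\al_i,\la)=1$ for all generators $\la\ne2\omega_i$ of $\Gamma$. The weight $2\omega_i-\al_i$ is an integral combination of these generators, so $b_i$ is central too. Thus $\sigma$ descends to the finite group $\Xi/\Z\Sigma$, which grades the algebra by Theorem \ref{main}(i). Twisting by a suitable $2$-cocycle of this group makes $\sigma=1$.

Now let $\sigma=1$, and choose the parameters listed above arbitrarily. Then (D1) holds and (D2a) is vacuous. Condition (D3) holds because $\al_i+\theta\al_i$ is not a root. A weight of $\Xi$ with $m\geq0$ is always $i$-admissible, since $m$ is even for $i=\bar i\in I_*$ and we can take $r=0$. This gives (D2c) and $\Gamma(\D)=\Gamma$. Finally, (D2b) says that $c_{i\bar i}=c_{\bar ii}$ on the non-special orbits.

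So a non-special orbit carries one nonzero scalar. A special orbit carries a nonzero pair, either $(c_{i\bar i},c_{\bar ii})$ or $(b_i,c_{ii})$. The group $\Hom(\Xi,\C^\times)$ rescales the parameters of different orbits independently. It acts on the pair with weights $(1,1)$ or $(1,2)$, and in both cases the quotient is a projective line.
\end{proof}

Thus the second parameter found for hermitian symmetric orbits in \cite{DS} is the only continuous one that can occur, and no other irreducible symmetric space has one. We finish with some other consequences of Theorem \ref{main}.

\medskip
\emph{The group $SL(2)$.} For $\Gamma=\N\al$ the pair $(b,c)$ is arbitrary, and we recover the spheres of \cite{Po} together with the quantum cone. For $\Gamma=X^+$, admissibility of $\omega$ leaves two algebras: the quantum plane and the $q$-Weyl algebra.

\medskip
\emph{Minimal nilpotent orbits.} Let $\g$ not be of type $A$, let $\psi$ be the highest root, and take $\Gamma=\N\psi$. Then $\Iw=\{i\}$, $i\notin I_*$ and $\al_i+\wb\al_i=\psi$. The element $c_{ii}\in\T_{-\psi}$ is arbitrary. Indeed, $\wb\al_i-\al_i$ is a simple root $\al_k$ only in type $C_2$, where $a_{ik}=-2$. So there is exactly one algebra with this weight monoid besides the Cartan product. This is a quantum analog of the existence and uniqueness of the Joseph ideal \cite{BJ}.

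\medskip
\emph{The sphere $Spin(7)/G_2$.} Here $\Gamma=\N\omega_3$ and $\Iw=\{3\}$. Neither $\al_3$ nor $\al_3+\wb\al_3=\al_1+\al_2+2\al_3$ belongs to $\Xi$. So the only algebra with this weight monoid is the Cartan product, which quantizes the cone over the spinor variety. The sphere itself has no $U_q(so(7))$-invariant quantization.

\medskip
\emph{Models.} Take $\Xi=X$ and $\T=\C[X]$. Choose all $b_i\ne0$, put $c_{ij}=0$ for $i\ne j$, and put
$$c_{ii}=q_i\,\frac{q_i-1}{q_i+1}\,b_i^2 .$$
This corresponds to $s=1/(1+q_i)$, for which $sq_i^r+(1-s)q_i^{-r}=1$ at $r=0$ and $r=1$. So every weight with $m\geq0$ is $i$-admissible, and (D1)--(D4) hold. Hence, for every $G$, there is a quantum spherical variety with finite automorphism group which contains each simple module exactly once.

\end{document}
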